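\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemm}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[equation]{Remark}
\def\Q{{\bf Q}}\def\Z{{\bf Z}}\def\N{{\bf N}}\def\FF{{\bf F}}\def\D{{\bf D}}
\def\Qbar{\overline{\bf Q}}
\def\O{{\mathscr O}}\def\G{{\mathscr G}}\def\M{{\mathscr M}}
\def\X{{\mathscr X}}\def\A{{\mathscr A}}\def\E{{\mathscr E}}
\def\U{{\mathscr U}}\def\cS{{\mathscr S}}\def\cH{{\mathscr H}}\def\cP{{\mathscr P}}
\def\Hom{{\rm Hom}}\def\MW{{\rm MW}}\def\LL{{\rm LL}}\def\JL{{\rm JL}}
\def\Lie{{\rm Lie}\,}
\def\et{{\rm \acute et}}\def\proet{{\rm pro\acute et}}

\begin{document}
\title{Modular parametrizations by the Drinfeld tower}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
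An abelian variety over ${\bf C}_p$ with good reduction is generated by the image of a covering of a Drinfeld half-plane if and only if it is defined over $\Qbar_p$ and its reduction is supersingular. An elliptic curve over a $p$-adic field $F$ is parametrized by the Drinfeld tower of $F$ if and only if its Weil--Deligne representation is indecomposable. In the supercuspidal case, the group of parametrizations satisfies the analogue of Tate's conjecture at every prime, including~$p$. Its $\Z$-dual is a lattice in the representation given by the classical local correspondences and, if $F=\Q_p$, the $p$-adic completion of this lattice gives the $p$-adic Langlands correspondence.
\end{abstract}
\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section*{Introduction}
Throughout, $p$ is any prime, $C$ is the completion of $\Qbar_p$, and $F\subset C$ is a finite extension of $\Q_p$, with absolute Galois group $\G_F$.

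The coverings of Drinfeld's half-plane play for $F$ the role that modular curves play for $\Q$. Their $\ell$-adic cohomology realizes the classical local Langlands correspondence \cite{Ca2,Fa2}. If $F=\Q_p$, their $p$-adic cohomology realizes the $p$-adic one, by a theorem of Colmez, Dospinescu and Nizio{\l} \cite{CDN} (see also \cite{DL,CDN2}). These are statements about Galois representations. For modular curves, such statements have a geometric source: an elliptic curve over $\Q$ is the image of a modular curve. We prove that the same happens locally:

$\bullet$ Drinfeld's coverings parametrize all abelian varieties over $\Qbar_p$ with supersingular reduction, and the tower of $F$ parametrizes all the elliptic curves over $F$ that the local Langlands correspondence allows;

$\bullet$ the parametrizations of a supercuspidal elliptic curve form an integral structure common to the $\ell$-adic and $p$-adic cohomologies of the tower.

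Two kinds of examples are classical. The half-plane lies in ${\bf G}_m$, so it maps to every Tate curve. The theorem of \v Cerednik and Drinfeld gives maps from its coverings to the Jacobians of Shimura curves. The second construction reaches countably many abelian varieties, all coming from number fields; we know of no earlier result for a general elliptic curve with supersingular reduction.

\subsection{The Drinfeld tower}
We write:

$\bullet$ $\varpi$ for a uniformizer of $F$, $\FF_q$ for its residue field, and $F_2$ for its unramified quadratic extension;

$\bullet$ $G={\bf GL}_2(F)$ and $\check G=D^*$, where $D$ is the quaternion division algebra over~$F$;

$\bullet$ $\check G_0=\O_D^*$ and $\check G_n=1+\varpi_D^n\O_D$ for $n\geq1$;

$\bullet$ $\Omega={\bf P}^1_F-{\bf P}^1(F)$, a rigid analytic curve over $F$.

Let $\M_n$ be the quotient by $\varpi^\Z$ of the $n$-th covering of Drinfeld \cite{Dr}, with its canonical model over $F$ (this is $\M_{n,F}^\varpi$ in \cite{CDN}). It is a $G$-equivariant Galois covering of $\Omega$ with group $\check G/\varpi^\Z\check G_n$. Its geometric components form a torsor under $F^*/{\rm Nrd}(\varpi^\Z\check G_n)$, on which $G$, $\check G$ and $\G_F$ act by the determinant, the reduced norm and the reciprocity map. A \emph{Drinfeld curve} of level $n$ for $F$ is a connected component of $\M_{n,C}$. All morphisms from these curves are rigid analytic.

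\subsection{Uniformization of abelian varieties}
A morphism to an abelian variety $A$ \emph{generates} $A$ if its image lies in no translate of a proper abelian subvariety.

\begin{theo}\label{A}
Let $A$ be an abelian variety over $C$ with good reduction. The following are equivalent.

{\rm (a)} $A$ is generated by a morphism from a Drinfeld curve, for some $F$ and $n$.

{\rm (b)} $A$ is defined over $\Qbar_p$ and its reduction is supersingular.

{\rm (c)} There is a finite extension $F_0$ of $\Q_p$ such that, for every $F\supset F_0$, the Drinfeld curve of level $1$ for $F$ has a morphism to $A$ with Zariski dense image.
\end{theo}

\begin{rema}
(i) No condition is imposed on the endomorphisms of $A$. This contrasts with the global case, where the simple factors of modular Jacobians are of ${\bf GL}_2$-type.

(ii) A simple abelian variety over $C$ with bad reduction receives a non-constant map from ${\bf G}_m$, by Raynaud's uniformization, and so it is generated by $\Omega_C$. Thus an elliptic curve over $\Qbar_p$ is parametrized by a Drinfeld curve exactly when it does not have good ordinary reduction.
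\end{rema}

\subsection{A local Shimura--Taniyama theorem}
We now fix $F$ and ask for morphisms defined over $F$. Let $E$ be an elliptic curve over $F$, let ${\rm WD}(E)$ be the Weil--Deligne representation on $H^1_\et(E_C,\Qbar_\ell)$, and let $\mathfrak f(E)$ be the exponent of its conductor. We call $E$ \emph{supercuspidal} if ${\rm WD}(E)$ is irreducible. In that case $\LL(E)$ and $\JL(E)$ denote the associated irreducible smooth representations of $G$ and $\check G$. They have trivial central character and are self-dual.

\begin{theo}\label{B}
The following are equivalent.

{\rm (a)} There is a non-constant $F$-morphism $\M_n\to E$ for some $n$.

{\rm (b)} ${\rm WD}(E)$ is indecomposable.

If they hold, one can take $n=\mathfrak f(E)-1$. If $E$ is supercuspidal, no smaller $n$ is possible.
\end{theo}

\subsection{The Mordell--Weil group and the Langlands correspondences}
Let $K/F$ be a finite Galois extension over which every geometric component of $\M_n$ has a point, and put
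$$\MW_n(E)=\big(E(\M_{n,K})/\{\text{locally constant maps}\}\big)^{{\rm Gal}(K/F)},\qquad
{\bf L}_n(E)=\Hom(\MW_n(E),\Z).$$
These are abstract $\Z[G\times\check G]$-modules, independent of $K$. For an abelian group $M$, write $M^\wedge_\ell=\varprojlim M/\ell^sM$.

\begin{theo}\label{C}
Let $E$ be supercuspidal and $n\geq\mathfrak f(E)-1$.

{\rm (i)} The group $\MW_n(E)$ is isomorphic to $\Z^\N$, the group ${\bf L}_n(E)$ is free, and
$${\bf L}_n(E)\otimes\Qbar_\ell\simeq\LL(E)\otimes\JL(E).$$

{\rm (ii)} For every prime $\ell$, including $\ell=p$, the map $f\mapsto f^*$ induces an isomorphism
$$\MW_n(E)^\wedge_\ell\simeq\Hom_{\G_F}\big(H^1_\et(E_C,\Z_\ell),H^1_\et(\M_{n,C},\Z_\ell)\big).$$

{\rm (iii)} If $E'$ satisfies the same hypotheses as $E$, then
$$\Hom_F(E,E')\otimes\Q\simeq\Hom_{G\times\check G}(\MW_n(E),\MW_n(E'))\otimes\Q.$$

{\rm (iv)} If $F=\Q_p$ and $L$ is a large enough finite extension of $\Q_p$, then
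$${\bf L}_n(E)^\wedge_p\otimes_{\Z_p}L\simeq\Pi(V_pE\otimes L)\otimes_L\JL(E),$$
where $V\mapsto\Pi(V)$ is the $p$-adic local Langlands correspondence of \cite{Co,CDP}.
\end{theo}

\begin{rema}
(i) Statement (ii) is the analogue of the theorems of Tate and Faltings on homomorphisms of abelian varieties. For proper curves over a $p$-adic field it is false in general, both for $\ell\neq p$ and for $\ell=p$.

(ii) The representation $\LL(E)\otimes\JL(E)$ is locally constant in $E$. By (iii), the lattice ${\bf L}_n(E)$ in it determines $E$ up to isogeny, and hence the Hodge filtration of $V_pE$. This holds for every $F$.

(iii) Statement (iv) is deduced from (ii) and the main theorem of \cite{CDN}, which we do not reprove. For $F\neq\Q_p$ we obtain a non-zero unitary Banach representation, but we do not claim that it is admissible or that it is the conjectural $p$-adic correspondent of $V_pE$.
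\end{rema}

\subsection{The proofs}
The special fibre of $\M_n$ is made of infinitely many proper curves, arranged in trees. A map from it to the reduction of an abelian variety is easy to write down, but lifting it imposes infinitely many $p$-adic conditions. We satisfy them one after another, by choosing the map suitably on components that lie further and further away.

In level $1$ this can be done by hand (\S\,\ref{s2}). On a regular model, the components of positive genus are Hermitian curves. The obstructions vanish provided that one can prescribe jets of order $q$ of maps from these curves, and a computation with their Dieudonn\'e module shows that one can. This proves (b)$\Rightarrow$(c) in Theorem~\ref{A}, by purely local means. The converse (\S\,\ref{s3}) combines the $\ell$-adic cohomology of the tower with a rigidity statement, Proposition~\ref{alb}.

In arbitrary level (\S\,\ref{s4}), we approximate $E$ by modular elliptic curves over a totally real field. Their parametrizations have a non-zero limit, but its coefficients are $p$-adic integers, so it is not a morphism. The irreducibility of $\LL(E)\otimes\JL(E)$ then gives so many $p$-adic solutions that those with coefficients in $\Z$ are dense among them. Passing to a limit of global objects is an idea familiar from patching \cite{six}.

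\section{Curves of infinite genus and abelian schemes}\label{s1}
In this section $K$ is a finite extension of $\Q_p$, with uniformizer $\pi$ and residue field $k$. If $\A$ is an abelian scheme over $\O_K$ or $\O_C$, we use the same letter for its $p$-adic completion. We write $A$ and $\bar A$ for its two fibres and $g$ for their dimension.

\subsection{Trees of curves}
A \emph{tree of curves} is a flat formal scheme $\X$, locally of finite type over $\O_K$, with smooth generic fibre $X$ and with a section $x_0$ in its smooth locus, such that:

$\bullet$ $\X_k$ is a reduced union of smooth, proper, geometrically connected curves $Y_v$, crossing transversally at rational points;

$\bullet$ the dual graph is an infinite, locally finite tree.

Let $J_v$ be the Jacobian of $Y_v$. For a $k$-vector space $Q$, the normalization sequence gives
\begin{equation}\label{coh}
H^0(\X,\O\otimes Q)=Q,\qquad H^1(\X,\O\otimes Q)=\prod\nolimits_v\big(H^1(Y_v,\O)\otimes_kQ\big).
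\end{equation}
By d\'evissage, the first equality holds for every $\O_K$-module $Q$ killed by a power of $\pi$. In particular all functions on $\X$ and on $\X_{\O_C}$ are constant, as observed in \cite[Rem.~A.2]{CDN}.

\begin{lemm}\label{ext}
Let $\A$ be an abelian scheme over $\O_K$. Every morphism $f:X\to A$ extends to $\X\to\A$, and $f$ is constant if its reduction $\bar f$ is. The same holds over $\O_C$. The first assertion also holds for open subsets of $\X$.
\end{lemm}
\begin{proof}
Over $\O_C$, and locally on $\X$, the map extends to an admissible blow-up, which we may take semistable. The formal fibres of $\X$ are discs and annuli, so the exceptional fibres are trees of projective lines. These are contracted in $\bar A$. Hence the inverse images of the open subsets of $\A$ come from open subsets of $\X$, and $f$ extends because $\X_k$ is reduced. If $\bar f$ is constant, then $f$ factors through an affine open subset of $\A$, and so it is constant.
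\end{proof}

\subsection{The abelian variety generated by a morphism}
\begin{prop}\label{alb}
Let $\A$ be an abelian scheme over $\O_C$ and $f:\X_{\O_C}\to\A$ a morphism with $f(x_0)=0$. If $\bar f$ takes values in an abelian subvariety $\bar B$ of $\bar A$, then $f$ takes values in an abelian subvariety of $A$ of dimension at most $\dim\bar B$.
\end{prop}
\begin{proof}
Let $B'\subset A^\vee(C)=\A^\vee(\O_C)$ be the group of line bundles whose pull-back to $\X_{\O_C}$ is trivial. We first show that $B'$ is Zariski closed.

Let ${\rm Spf}\,R$ be an affine open subset of $\A^\vee$. Let $\cP$ be the pull-back of the Poincar\'e bundle to $\X\widehat\otimes R$; it is rigidified along $x_0$. By \eqref{coh}, a trivialization compatible with the rigidification is unique when it exists. We construct ideals $I_r\ni\pi^r$ of $R$ with the following property: $\cP$ is trivial over an $R/\pi^r$-algebra $R'$ if and only if $I_rR'=0$.

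The dual graph is a tree, so for $I_1$ we can take the ideal of the locus where all the maps ${\rm Spec}(R/\pi)\to J_v$ vanish. Suppose $I_r$ constructed. If $\cP$ is trivial over an $R/\pi^{r+1}$-algebra $R'$, then $I_1R'\subset\pi R'$ and $I_rR'\subset\pi^rR'$, so $I_1I_rR'=0$. In $R/I_1I_r$, the ideal $Q=I_r/I_1I_r$ has square zero and is killed by $\pi$. The obstruction to lifting the trivialization from $R/I_r$ to $R/I_1I_r$ lies in $H^1(\X,\O\otimes Q)$. By \eqref{coh}, this is a product of copies of $Q$, functorially in $Q$. We define $I_{r+1}/I_1I_r$ as the ideal generated by the coordinates of the obstruction; it has the required property.

We have $I_{r+1}+\pi^rR=I_r$. So $I=\bigcap I_r$ satisfies $I+\pi^rR=I_r$, and a point $R\to\O_C$ lies in $B'$ exactly when it kills $I$. Thus $B'$ is a closed analytic subset of $A^\vee$, hence an algebraic subgroup by GAGA.

Let $\ell\neq p$. An $\ell^s$-torsion point of $\A^\vee$ defines a $\mu_{\ell^s}$-torsor on $\A$. If this torsor splits over $\bar B$, its pull-back splits on the special fibre, and hence on $\X_{\O_C}$. So $B'$ contains at least $\ell^{2s(g-\dim\bar B)}$ points killed by $\ell^s$, and $\dim B'\geq g-\dim\bar B$.

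Choose an endomorphism $\psi$ of $\A$ such that the image of $\psi^\vee$ is the identity component of $B'$. Then $(\psi f)^*$ kills $\A^\vee(\O_C)$, so $\bar\psi\bar f$ induces the zero map from $\bar A^\vee$ to each $J_v$. Therefore $\bar\psi\bar f$ is constant, and $\psi f=0$ by Lemma~\ref{ext}. The identity component of $\ker\psi$ is the subvariety we want.
\end{proof}

\subsection{Lifting morphisms from the special fibre}\label{lift}
From now on $\A$ is defined over $\O_K$. Put
$$\Lambda_v=\Hom_k(J_v,\bar A),\qquad\Lambda=\prod\nolimits_v\Lambda_v,\qquad\MW(\A)=\A(\X)/\A(\O_K).$$
The group $\Lambda$ is that of the morphisms $\X_k\to\bar A$ modulo constants. By Lemma~\ref{ext}, reduction embeds $\MW(\A)$ in $\Lambda$.

Let $Y$ be a finite connected union of components, and $Y^{(r)}\subset\X$ the subscheme defined by the $r$-th power of its ideal. In $\Lambda_Y=\prod_{Y_v\subset Y}\Lambda_v$, let $\Lambda_{Y,r}$ be the subgroup of the maps that lift to $Y^{(r)}\to\A$. It depends only on $\A$ modulo $\pi^r$. Its index is a power of $p$, because the successive obstructions lie in coherent cohomology groups of $Y$. Define a closed submodule of the compact module $\Lambda^\wedge_p=\prod_v(\Lambda_v\otimes\Z_p)$ by
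$$N(\A)=\{\lambda\in\Lambda^\wedge_p\ :\ \lambda_Y\in\Lambda_{Y,r}\otimes\Z_p\text{ for all $Y$ and $r$}\}.$$
If $\lambda\in\Lambda\cap N(\A)$, the lifts of $\lambda$ to the $Y^{(r)}$ form an inverse system of finite non-empty sets. A point of the limit is a morphism $\X\to\A$. Hence
\begin{equation}\label{inter}
\MW(\A)=\Lambda\cap N(\A).
\end{equation}

\begin{lemm}\label{div}
There is an integer $c$, depending only on $K$, with the following property. If $\lambda\in\Lambda$ and $p^s\lambda\in\MW(\A)$ for some $s$, then $p^c\lambda\in\MW(\A)$.
\end{lemm}
\begin{proof}
Let $\A_r$ be the kernel of $\A(\O)\to\A(\O/\pi^r)$, a Zariski sheaf on $\X$. The group $\MW(\A)$ is the kernel of the connecting map $\Lambda\to H^1(\X,\A_1)$, so it is enough to bound the torsion of the target.

Take $c$ with $(\pi^c)=(p^2)$. The logarithm identifies $\A_c$ with $\O^g$, and $H^1(\X,\O)$ is torsion-free by \eqref{coh}. The sheaf $\A_1/\A_c$ is an iterated extension of $c-1$ copies of $\O_{\X_k}^g$. So it is killed by $p^c$, and its global sections are constant and lift to $\A_1$. Thus $H^1(\X,\A_c)$ is a torsion-free subgroup of $H^1(\X,\A_1)$, and the quotient is killed by~$p^c$.
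\end{proof}

The next lemma will let us pass from $N(\A)$ to $\MW(\A)$.

\begin{lemm}\label{alg}
Let $\Theta=\prod_{i\geq1}\Theta_i$ be a product of free $\Z$-modules of finite rank. Let $N\subset\Theta^\wedge_p$ be a closed submodule whose projection to every finite subproduct has finite index, and let $M=\Theta\cap N$. Then $M\simeq\Theta$ as a group, $M^\wedge_p=N$, and $M^\wedge_\ell=\Theta^\wedge_\ell$ for $\ell\neq p$. Moreover $\Hom(M,\Z)$ is free and $\Hom(M,\Z)\otimes\Q=\bigoplus_i\Hom(\Theta_i,\Q)$.
\end{lemm}
\begin{proof}
Let $N_j$ be the projection of $N$ to the first $j$ factors, and $M_j=N_j\cap\prod_{i\leq j}\Theta_i$. Then $M_j\otimes\Z_p=N_j$ and $M_j[1/p]=\prod_{i\leq j}\Theta_i[1/p]$. It follows that $M_{j+1}\to M_j$ is surjective, hence split. So $M=\varprojlim M_j$ is the product of $M_1$ and of the kernels of these maps, and $M^\wedge_\ell=\varprojlim(M_j\otimes\Z_\ell)$ for every $\ell$. Finally, by Specker's theorem \cite{Sp}, every homomorphism $\Z^\N\to\Z$ factors through finitely many coordinates. Hence $\Hom(M,\Z)=\varinjlim\Hom(M_j,\Z)$.
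\end{proof}

\subsection{The Kummer map}
Let $\U$ run through the connected quasi-compact open subsets of $\X$ that contain $x_0$. Their generic fibres $U$ are affinoids. Put $P(U)=(A(U)/A(K))^\wedge_p$.

\begin{lemm}\label{kum}
{\rm (i)} Reduction induces an injection $\varprojlim_UP(U)\to N(\A)$.

{\rm (ii)} The Kummer map $P(U)\to H^1_\et(U_C,T_pA)$ is injective, with torsion-free cokernel.
\end{lemm}
\begin{proof}
We identify $A(U)/A(K)$ with the group of maps vanishing at $x_0$, and use the subscript $0$ for kernels of restriction to $x_0$.

(i) Let $Y$ be the closure of $\U_k$. A map $\U_k\to\bar A$ extends to $Y$, so we have an exact sequence $0\to\A_1(\U)_0\to A(U)_0\to\Lambda_Y$. The first term is $p$-adically complete, since it contains $\A_c(\U)_0\simeq\O(\U)_0^g$ with a quotient killed by $p^c$. Hence it is also the kernel of $P(U)\to\Lambda_Y\otimes\Z_p$. In the limit this kernel becomes $\A_1(\X)_0=0$. The image lies in $N(\A)$ because each of the subschemes used to define $N(\A)$ is contained in some $\U$.

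(ii) The Kummer sequences give an exact sequence
$$0\to P(U)\to\varprojlim\nolimits_sH^1_\et(U,A[p^s])_0\to T_pH^1_\et(U,A),$$
whose last term is torsion-free. The point $x_0$ splits the Hochschild--Serre sequence, so the middle term is $H^1_\et(U_C,T_pA)^{\G_K}$. This is a saturated submodule of the torsion-free module $H^1_\et(U_C,T_pA)$.
\end{proof}

\section{The first covering}\label{s2}
In this section $\A$ is an abelian scheme over $\O_{F_2}$ \emph{such that the Frobenius endomorphism of $\bar A$ over $\FF_{q^2}$ is $-q$}.

\subsection{Jets of maps from the Hermitian curve}
Let $Y$ be the smooth plane curve $z^q+z=y^{q+1}$ over $\FF_{q^2}$, let $J$ be its Jacobian, and let $P=(0,0)$. The function $y$ is a local parameter at $P$. The curve $Y$ has genus $q(q-1)/2$ and $q^3+1$ rational points, so the Frobenius of $J$ is $-q$. We shall use the torus action on its Dieudonn\'e module; for the structure of this module modulo $p$, see \cite{PW}.

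\begin{prop}\label{jets}
The restriction map $\bar A(Y)\to\bar A(\FF_{q^2}[y]/y^{q+1})$ is surjective.
\end{prop}
\begin{proof}
Write $q=p^d$. The jets that vanish at $P$ form a finite $p$-group, filtered by the order of vanishing, with graded pieces $\Lie\bar A\cdot y^j$ for $1\leq j\leq q$. For each such $j$ and each $\xi\in\Lie\bar A$, we must find a map with leading term $\xi y^j$. Composing with $(z,y)\mapsto(z^p,y^p)$ changes $\xi y^j$ into $\xi y^{pj}$. So it is enough to treat $j=m$, with $m<q$ prime to $p$. We may also look for the map in $\Hom(J,\bar A)\otimes\Z_p$.

The group $T=\FF_{q^2}^*$ acts on $Y$ by $(z,y)\mapsto(\zeta^{q+1}z,\zeta y)$. The forms $z^by^{a-1}dy$, with $a\geq1$, $b\geq0$ and $a+b\leq q-1$, are a basis of $H^0(Y,\Omega^1)$. Such a form has weight $j=a+(q+1)b$ and begins with $y^{j-1}dy$; call it $\omega_j$. The weights are distinct, and modulo $q^2-1$ they form a set $\Phi$ given by
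$$\Phi=\{r+qs:0\leq s<r\leq q-1\},\qquad-\Phi=\{r+qs:0\leq r<s\leq q-1\}.$$
The two sets are disjoint. So, with $W=W(\FF_{q^2})$, the module $\D=H^1_{\rm cris}(Y/W)$ is a sum of eigenspaces $\D_j$ of rank $1$, indexed by $j\in\Phi\cup-\Phi$. The Frobenius $\varphi$ satisfies $p\D\subset\varphi\D$, and its kernel on $\D/p$ is $H^0(Y,\Omega^1)$. Hence
$$\varphi\D_j=p\D_{pj}\quad(j\in\Phi),\qquad\varphi\D_j=\D_{pj}\quad(j\in-\Phi).$$

For $0\leq i<d$, write $p^im=r+qs$ with $0\leq r<q$. Then $s<p^i\leq r$, since $m<q$ and $r$ is a non-zero multiple of $p^i$. So $p^im\in\Phi$, and $p^{i-d}m\equiv s+qr\in-\Phi$. This has two consequences:

$\bullet$ $\varphi^i\D_m=p^i\D_{p^im}$ for $0\leq i<d$, and $\varphi^i\D_m=\D_{p^im}$ for $-d\leq i<0$;

$\bullet$ $m$ is the only element $j$ of its orbit under multiplication by $p$ such that $j\in\Phi$ and $p^{-1}j\notin\Phi$. Distinct values of $m$ therefore have distinct orbits, and the orbit of $m$ contains none of the integers $1,\dots,m-1$.

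Let $\D(\bar A)=H^1_{\rm cris}(\bar A/W)$. Given a $W$-linear map $\beta_0:\D(\bar A)\to\D_m$, put
$$\beta=\sum_{i=-d}^{d-1}\varphi^i\circ\beta_0\circ\varphi^{-i}.$$
This map commutes with $\varphi$, because $\varphi^{2d}=-q$ on both sides. It sends $\D(\bar A)$ into $\D$, by the first consequence and because $\varphi$ and $p\varphi^{-1}$ preserve $\D(\bar A)$. By Tate's theorem at $p$ \cite{WM}, $\beta=\lambda^*$ for some $\lambda\in\Hom(J,\bar A)\otimes\Z_p$.

The element $\lambda$ is fixed by the idempotent of $\Z_p[T]$ attached to the orbit of $m$. By the second consequence, this idempotent kills the graded pieces of degree less than $m$. So the jet of $\lambda$ is $\xi y^m+\cdots$ for some $\xi$. If $\omega$ is an invariant form on $\bar A$, the component of weight $m$ of $\lambda^*\omega$ is then $m\langle\omega,\xi\rangle\omega_m$. It is also $\beta_0(\omega)$ modulo $p$. As $\beta_0$ is arbitrary, so is $\xi$.
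\end{proof}

\subsection{A regular model}
The geometry of the first covering was studied by Teitelbaum \cite{Te}, Pan \cite{Pa} and Junger \cite{Ju}. We need a model over an unramified base, which will not be semistable, and we construct it directly.

Fix a vertex $o$ of the Bruhat--Tits tree. The letters $v$ and $w$ will denote vertices at even and odd distance from $o$, and $v\sim w$ means that they are adjacent. The standard model $\widehat\Omega$ of $\Omega$ is regular, with one component ${\bf P}^1_s$ for each vertex $s$. To a unit $u$ on $\Omega$ one attaches the harmonic cochain $(s\to s')\mapsto{\rm ord}_{s'}u-{\rm ord}_su$. This identifies $\O(\Omega)^*/F^*$ and $\O(\Omega_C)^*/C^*$ with the group of integral harmonic cochains; moreover ${\rm Pic}(\Omega_C)=0$ \cite[\S2.7]{FvdP}.

Choose a perfect matching of the tree. Give an edge $v\to w$ the value $-q$ if it belongs to the matching, and $1$ otherwise. This cochain is harmonic, so it comes from some $u\in\O(\Omega)^*$ with ${\rm ord}_ou=0$. Then
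\begin{equation}\label{divu}
{\rm div}\,u\equiv\sum\nolimits_w{\bf P}^1_w\pmod{q+1}.
\end{equation}
Choose $\varepsilon\in\O_{F_2}^*$ with $\bar\varepsilon^q=-\bar\varepsilon$, and let $\Sigma\to\Omega_{F_2}$ be the covering $y^{q+1}=\varepsilon u$.

\begin{lemm}\label{sigma}
The curve $\Sigma_C$ is a Drinfeld curve of level $1$.
\end{lemm}
\begin{proof}
Such a curve is a connected ${\bf SL}_2(F)$-equivariant covering of $\Omega_C$. Its group is the kernel of the norm $\FF_{q^2}^*\to\FF_q^*$. So it is given by an invariant class of order $q+1$ in $H^1_\et(\Omega_C,\mu_{q+1})$, the group of harmonic cochains modulo $q+1$. Since ${\bf SL}_2(F)$ is transitive on the edges $v\to w$, the invariant classes are the multiples of the class of~$u$.
\end{proof}

Let $\cS$ be the normalization of $\widehat\Omega\otimes\O_{F_2}$ in $\Sigma$. By \eqref{divu}, it is obtained locally by extracting a $(q+1)$-th root of an equation of the regular divisor $\sum_w{\bf P}^1_w$. Hence $\cS$ is regular, and its special fibre is
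$$\sum\nolimits_vY_v+(q+1)\sum\nolimits_wD_w,$$
where $D_w\simeq{\bf P}^1$ and $Y_v$ is a smooth cyclic covering of ${\bf P}^1_v$. If $v\sim w$, the curves $Y_v$ and $D_w$ meet transversally at one rational point, and there are no other intersections. It follows that
$$D_w^2=-1,\qquad Y_v^2=-(q+1)^2.$$

Take a coordinate $z$ on ${\bf P}^1_v$, defined over $\FF_q$ and vanishing at a chosen node. Up to $(q+1)$-th powers, the reduction of $u$ on ${\bf P}^1_v$ is $\gamma(z^q-z)$ with $\gamma\in\FF_q^*$, and $\gamma$ is a $(q+1)$-th power in $\FF_{q^2}$. So $Y_v$ has equation $y^{q+1}=\bar\varepsilon(z^q-z)$. The coordinate $-\bar\varepsilon z$ identifies $Y_v$, with its chosen node, with $(Y,P)$.

\subsection{The extension theorem}
Below, $Z$ denotes a finite effective sum of components, viewed as a closed subscheme of $\cS$. Morphisms are over $\O_{F_2}$.

\begin{lemm}\label{step}
Let $\Gamma$ be a component. A morphism $f:Z\to\A$ extends to $Z+\Gamma$ in each of the following cases:

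{\rm (a)} $\Gamma=D_w$ and $Z\cdot\Gamma=1$;

{\rm (b)} $\Gamma=Y_v$ occurs in $Z$, and $Z\cdot\Gamma\leq-(q^2-q-1)$;

{\rm (c)} $\Gamma=Y_v$ does not occur in $Z$, it meets $Z$ in at most one point, and $Z\cdot\Gamma\leq q+1$.

In case {\rm (c)}, one can arrange that $f(Y_v)$ is not contained in a given proper closed subset of $\bar A$.
\end{lemm}
\begin{proof}
Suppose that $\Gamma$ occurs in $Z$. The ideal of $Z$ in $Z+\Gamma$ is $\O_\Gamma(-Z)$ and has square zero. The tangent bundle of $\A$ is trivial, so the obstruction lies in $H^1(\Gamma,\O(-Z))^g$. This group vanishes: in (a) the degree is $-1$ on a projective line, and in (b) it exceeds the degree $q^2-q-2$ of the canonical bundle.

Suppose that $\Gamma$ does not occur in $Z$. As $\cS$ is regular, $\O_{Z+\Gamma}=\O_Z\times_{\O_{Z\cap\Gamma}}\O_\Gamma$. So we need a morphism $\Gamma\to\bar A$ that agrees with $f$ on $Z\cap\Gamma$. In (a) we take a constant map, and in (c) we apply Proposition~\ref{jets}.

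In (c), the possible choices form a coset of a subgroup of finite index in $\bar A(Y)$. By the theorems of Tate \cite{Ta1,WM}, $\bar A$ and $J$ are isogenous to powers of the same elliptic curve $E_0$. So $E_0(Y)$ is infinite, and our coset contains a translate of the image of $(mE_0(Y))^g$ for some $m\geq1$. It is therefore Zariski dense in $\bar A$ over the function field of $Y$. This gives the last assertion.
\end{proof}

For a finitely supported function $a$ from the even vertices to $\N$, put
$$Z(a)=\sum\nolimits_va_v\Big(Y_v+\sum\nolimits_{w\sim v}D_w\Big).$$
The intersection numbers above give
\begin{equation}\label{lap}
Z(a)\cdot D_w=0,\qquad Z(a)\cdot Y_v=\sum\nolimits_{d(v,v')=2}(a_{v'}-a_v).
\end{equation}
Let $|v|=d(o,v)/2$, and let $Z_r=Z(a)$ for the function $a_v=\max(r-|v|,0)$. The formal scheme $\cS$ is the inductive limit of the $Z_r$.

\begin{theo}\label{oka}
Every morphism $Z_r\to\A$ extends to a morphism $\cS\to\A$. The extension can be chosen so that $\Sigma_C\to A_C$ has Zariski dense image.
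\end{theo}
\begin{proof}
We go from $Z_r$ to $Z_{r+1}$ by increasing $a_v$ by $1$ for each $v$ with $|v|\leq r$, in order of increasing $|v|$. To increase $a_v$, we first add $Y_v$ and then each adjacent $D_w$. By \eqref{lap}, the additions of the $D_w$ fall under case (a) of Lemma~\ref{step}. It remains to examine the addition of $Y_v$ to the current divisor $Z$.

$\bullet$ Let $v=o$. If $r=0$, we are in case (c). Otherwise $Z\cdot Y_o=-q(q+1)$, and we are in case (b).

A vertex $v\neq o$ has at distance $2$ one vertex with smaller $|\cdot|$, $q-1$ vertices with the same $|\cdot|$, and $q^2$ vertices with larger $|\cdot|$. The first has already been treated and the last $q^2$ have not.

$\bullet$ If $0<|v|<r$, the corresponding differences $a_{v'}-a_v$ are $2$, at most $1$, and $-1$. So $Z\cdot Y_v\leq2+(q-1)-q^2$, and we are in case (b).

$\bullet$ If $0<|v|=r$, the differences are $2$, at most $1$, and $0$. So $Z\cdot Y_v\leq q+1$. The curve $Y_v$ does not occur in $Z$ and meets it only at the node pointing towards $o$. We are in case (c).

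This proves the first assertion. For the second, enumerate the countably many proper closed subsets of $\bar A$, and use the last part of Lemma~\ref{step} to avoid one of them at each stage. Then $\bar f$ has dense image. A proper closed subvariety of $A_C$ has a reduction of dimension less than $g$, so it cannot contain the image of $f$.
\end{proof}

\section{The special fibre of the tower}\label{s3}
\subsection{Consequences of non-abelian Lubin--Tate theory}
Fix $\ell\neq p$. We use the following result of Carayol and Faltings \cite{Ca1,Ca2,Fa2}, recalled in \cite[Prop.~5.1]{CDN}. The space $H^1_{\et,c}(\M_{n,C},\Qbar_\ell)$ is the direct sum of two parts. The first is a sum of twists of the Steinberg representation, on which $\G_F$ acts through a finite quotient. The second is
\begin{equation}\label{nalt}
\bigoplus\nolimits_\sigma\sigma\otimes\LL(\sigma)^\vee\otimes\JL(\sigma).
\end{equation}
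Here $\sigma$ runs through the irreducible representations of dimension $2$ of the Weil group, with conductor exponent at most $n+1$, such that $(\det\sigma)(1)$ is trivial on $\varpi$. In particular $(\det\sigma)(1)$ has finite order, and the eigenvalues of a geometric Frobenius on $\sigma$ are products of $q^{1/2}$ and roots of unity.

\begin{prop}\label{model}
Let $K/F$ be a large enough finite Galois extension, with group $\Delta$. Then $\M_{n,K}$ has a $G\times\check G\times\Delta$-equivariant model $\X$ with the following properties.

{\rm (i)} $\X$ is a finite disjoint union of trees of curves, and $G$ has finitely many orbits on the set of components $Y_v$.

{\rm (ii)} $\bigoplus_vH^1_\et(Y_{v,\bar k},\Qbar_\ell)$ is isomorphic to \eqref{nalt}.

{\rm (iii)} All the $J_v$ are supersingular.
\end{prop}
\begin{proof}
An equivariant semistable model is constructed in \cite[Prop.~A.1]{CDN}. Its quotient by a cocompact subgroup of $G$ is a model of a proper curve. So its components are proper and form finitely many orbits, and the rationality conditions of \S\,\ref{s1} hold once $K$ is large.

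Let $\mathscr T$ be the dual graph. The theory of vanishing cycles filters $H^1_{\et,c}(\M_{n,C},\Qbar_\ell)$ with graded pieces
$$H^1_c(\mathscr T,\Qbar_\ell),\qquad\bigoplus\nolimits_vH^1_\et(\widetilde Y_{v,\bar k},\Qbar_\ell),\qquad H_1(\mathscr T,\Qbar_\ell)(-1),$$
where $\widetilde Y_v$ is the normalization. Their weights are $0$, $1$ and $2$. The weight $2$ does not occur in the description above. Hence $\mathscr T$ has no cycles, and the $Y_v$ are smooth. The part of weight $1$ gives (ii), and its Frobenius eigenvalues give (iii).
\end{proof}

\subsection{Proof of Theorem~\ref{A}}
It is clear that (c) implies (a).

Assume (b). Choose $F_0$ over which $A$ has a model with good reduction, whose Frobenius is the positive square root of the cardinality of the residue field. If $F\supset F_0$, the Frobenius over $\FF_{q^2}$ is $q$. The unramified quadratic twist of the model over $F_2$ has Frobenius $-q$. Theorem~\ref{oka}, with $r=0$, and Lemma~\ref{sigma} now give (c).

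Assume (a). By Proposition~\ref{model} and Lemma~\ref{ext}, there are a tree of curves $\X$ with supersingular $J_v$ and a morphism $f:\X_{\O_C}\to\A$ that generates $A$. We may assume $f(x_0)=0$. By Proposition~\ref{alb}, $\bar f$ generates $\bar A$. So $\bar A$ is a quotient of a finite product of the $J_v$, and it is supersingular.

The $J_v$ fall into finitely many isomorphism classes. After enlarging $K$, we may therefore assume that $\bar A$ is defined over $k$, and that Frobenius is the same integer on $\bar A$ and on every $J_v$. Then all homomorphisms $J_v\to\bar A$ are defined over $k$, and so is $\bar f$. For $\tau\in\G_K$, the reduction of
$$(f,f^\tau):\X_{\O_C}\to\A\times\A^\tau$$
takes values in the diagonal. By Proposition~\ref{alb}, $(f,f^\tau)$ takes values in an abelian subvariety of dimension at most $g$. This subvariety surjects onto both factors, so $A^\tau$ is isogenous to $A$.

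Choose a polarization and a level structure on $A$, which give a $C$-point of a moduli space defined over $\Q$. An isogeny class gives only countably many such points. So the stabilizer of our point in $\G_K$ is closed and of countable index, hence open by Baire's theorem. By the theorem of Ax--Sen--Tate, the point is defined over $\Qbar_p$. This proves (b).\qed

\section{Elliptic curves}\label{s4}
\subsection{Potentially multiplicative reduction}
In this case ${\rm WD}(E)$ is indecomposable, and $E$ is the twist of a Tate curve by a character $\chi$ of order at most $2$. Let $F_\chi$ be the corresponding extension and $n=\mathfrak f(E)-1$. If $\chi$ is unramified, then $n=0$. Otherwise $n=2a-1$, where $a$ is the conductor exponent of $\chi$, and ${\rm Nrd}(\check G_n)=1+\varpi^a\O_F$. In both cases $\chi$ is trivial on ${\rm Nrd}(\varpi^\Z\check G_n)$, so the field of constants of $\M_n$ contains $F_\chi$. The composite
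$$\M_n\to\Omega_{F_\chi}\subset{\bf G}_{m,F_\chi}\to E_{F_\chi}\to E$$
proves Theorem~\ref{B} for $E$.

\subsection{Morphisms on the special fibre}
From now on $E$ has potentially good reduction. Then ${\rm WD}(E)$ is semisimple, so it is indecomposable exactly when $E$ is supercuspidal. Take $K$, $\Delta$ and $\X$ as in Proposition~\ref{model}, with $K$ so large that $E_K$ has a smooth model $\E$.

We apply \S\,\ref{s1} to each connected component of $\X$ and take the product. The group $G\times\check G\times\Delta$ acts on $\Lambda$ and on $N=N(\E)$, and \eqref{inter} gives
$$\MW_n(E)=\Lambda^\Delta\cap N^\Delta.$$
This group is non-zero if and only if there is a non-constant $F$-morphism $\M_n\to E$. Indeed, if the class of $f$ is invariant, then $\sum_{\delta\in\Delta}\delta f$ is defined over $F$ and has class $|\Delta|f$.

We have $\Lambda^\Delta=\prod_O\Theta_O$, where $O$ runs through the $\Delta$-orbits of components and $\Theta_O=(\prod_{v\in O}\Lambda_v)^\Delta$. Put ${\bf V}(E)=\bigoplus_O\Hom(\Theta_O,\Q)$.

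\begin{lemm}\label{V}
If $E$ is supercuspidal and $n\geq\mathfrak f(E)-1$, then ${\bf V}(E)\otimes\Qbar_\ell\simeq\LL(E)\otimes\JL(E)$. Otherwise ${\bf V}(E)=0$.
\end{lemm}
\begin{proof}
By \cite{Ta1}, Frobenius acts semisimply on the Tate modules, and $\Lambda_v\otimes\Q_\ell=\Hom_{\G_k}(H^1(\bar E),H^1(Y_v))$. We dualize and take $\Delta$-invariants, and obtain
$${\bf V}(E)\otimes\Qbar_\ell=\Hom_{\G_F}\Big(H^1_\et(E_C,\Qbar_\ell),\bigoplus\nolimits_vH^1_\et(Y_{v,\bar k},\Qbar_\ell)\Big).$$
Now apply Proposition~\ref{model}\,(ii).
\end{proof}

This proves that (a) implies (b) in Theorem~\ref{B}, and also the lower bound on $n$. \emph{In the rest of the paper, $E$ is supercuspidal and $n\geq\mathfrak f(E)-1$.}

\subsection{Approximation by global curves}
\begin{lemm}\label{glob}
For every $r\geq1$, there is an elliptic curve $E_r$ over $F$, with a smooth model $\E_r$ over $\O_K$, such that $\MW_n(E_r)\neq0$ and $\E_r\simeq\E$ modulo $\pi^r$, compatibly with $\Delta$.
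\end{lemm}
\begin{proof}
Fix a Weierstrass equation of $E$ over $F$, and a change of variables over $K$ that turns it into an equation of $\E$. If the coefficients of $E_r$ are close enough to those of $E$, the same change of variables gives a smooth model congruent to $\E$ modulo $\pi^r$. The action of $\Delta$ on the two models is given by the same substitutions. In particular ${\rm WD}(E_r)\simeq{\rm WD}(E)$.

Let $\widetilde F$ be a totally real field of even degree, with a place $\mathfrak p$ such that $\widetilde F_{\mathfrak p}=F$. By \cite[Th.~5]{FLS}, all elliptic curves over $\widetilde F$ are modular, apart from those with $j$-invariant in a finite set. Since $\widetilde F$ is dense in $F$, we can take $E_r$ defined over $\widetilde F$ and modular.

Its automorphic representation has trivial central character and component $\LL(E)$ at $\mathfrak p$. So it transfers to the quaternion algebra ramified exactly at $\mathfrak p$ and at all real places but one. Consider a Shimura curve for this algebra, of level $\check G_n$ at $\mathfrak p$ and of small enough level elsewhere, and let $S$ be its quotient by the centre. By \cite{Ca1}, $H^1(E_r)$ occurs in $H^1(S)$. By \cite{Fa1}, $E_r$ is a quotient of the Jacobian of $S$, and so there is a non-constant $\widetilde F$-morphism $S\to E_r$.

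By the uniformization theorem of \v Cerednik--Drinfeld \cite{Dr,BZ} (see \cite[Prop.~5.4]{CDN}), $S_F^{\rm an}$ is a finite disjoint union of quotients of $\M_n$ by discrete subgroups of $G$. One of the composites $\M_n\to S_F^{\rm an}\to E_r$ is non-constant.
\end{proof}

\begin{prop}\label{big}
The projection of $N^\Delta$ to every finite product of the $\Theta_O\otimes\Z_p$ has finite index.
\end{prop}
\begin{proof}
We first show that $N^\Delta\neq0$. The curves $\E_r$ have the same special fibre as $\E$, so each $\MW_n(E_r)$ is a subgroup of $\Lambda^\Delta$. Write a non-zero element of it as $p^s\mu$, with $\mu\notin p\Lambda$. By Lemma~\ref{div}, $\lambda_r=p^c\mu$ lies in $\MW_n(E_r)$.

Let $v_1,\dots,v_t$ represent the $G$-orbits of components. After translating by an element of $G$, we may assume that one of the coordinates of $\lambda_r$ at $v_1,\dots,v_t$ is not divisible by $p^{c+1}$. Let $\lambda$ be a limit point of the $\lambda_r$ in the compact group $\Lambda^\wedge_p$. It is non-zero and $\Delta$-invariant. For $r\geq r'$, the subgroups $\Lambda_{Y,r'}$ of \S\,\ref{lift} are the same for $\E_r$ and for $\E$. So they contain $(\lambda_r)_Y$, and therefore $\lambda\in N$.

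The annihilator of $N^\Delta$ in ${\bf V}(E)\otimes\Q_p$ is thus a proper subspace, stable under $G\times\check G$. By Lemma~\ref{V}, ${\bf V}(E)$ is absolutely irreducible. So the annihilator is zero, which is the assertion.
\end{proof}

We can now apply Lemma~\ref{alg} to $\Lambda^\Delta$ and $N^\Delta$. It gives $\MW_n(E)\simeq\Z^\N$ and shows that ${\bf L}_n(E)$ is a free lattice in ${\bf V}(E)$. This completes the proofs of Theorem~\ref{B} and of Theorem~\ref{C}\,(i). It also gives
\begin{equation}\label{compl}
\MW_n(E)^\wedge_p=N^\Delta,\qquad\MW_n(E)^\wedge_\ell=\Big(\prod\nolimits_v\Lambda_v\otimes\Z_\ell\Big)^\Delta\quad(\ell\neq p).
\end{equation}

\subsection{The Tate conjecture}
We prove Theorem~\ref{C}\,(ii).

\subsubsection{The case $\ell\neq p$}
Vanishing cycles give an exact sequence
$$0\to\prod\nolimits_vH^1_\et(Y_{v,\bar k},\Z_\ell)\to H^1_\et(\M_{n,C},\Z_\ell)\to\prod\nolimits_{\rm nodes}\Z_\ell(-1).$$
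For weight reasons, an equivariant map from $H^1_\et(E_C,\Z_\ell)$ lands in the first term. The result follows from \cite{Ta1} and \eqref{compl}.

\subsubsection{The case $\ell=p$}
Put $T=T_pE$ and $V=V_pE$. Let $U$ run through the affinoids that meet each connected component of $\M_{n,K}$ as in Lemma~\ref{kum}. Consider the Fr\'echet space
$$\cH=\big(\varprojlim\nolimits_UH^1_\et(U_C,V)\big)^{\G_F}=\Hom_{\G_F}\big(V,H^1_\proet(\M_{n,C},\Q_p(1))\big),$$
where the second equality comes from the Weil pairing. The results of \cite{CDN} give an exact sequence of Fr\'echet representations of $G\times\check G$,
\begin{equation}\label{cdn}
\O(\M_n)\otimes_F\Hom_{\G_F}(V,C)\xrightarrow{\ \exp\ }\cH\to\mathscr Q\to0,
\end{equation}
in which $\mathscr Q$ has no closed invariant subspace other than $0$ and itself. On $U$, the map $\exp$ sends a function $h$ to $p^{-s}$ times the Kummer class of $\exp(p^sh)$, for $s$ large.

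To obtain \eqref{cdn}, extend the coefficients and decompose under $\check G$, which acts through a finite quotient. Its irreducible representations of dimension greater than $1$ are the $\JL(M)$, for supercuspidal $(\varphi,N,\G_F)$-modules $M$. By \cite[Th.~0.8 and Prop.~2.4]{CDN}, the contribution of $\JL(M)$ to $\mathscr Q$ is
$$\JL(M)\otimes\LL(M)^*\otimes\Hom_{\G_F}\big(V,({\rm B}_{\rm cris}^+\otimes M)^{\varphi=p}\big).$$
By \cite[Prop.~2.5]{CDN}, the last factor is non-zero for at most one $M$, and it then has dimension $1$. The characters of $\check G$ are covered by \cite[Th.~1.8]{CDN}. For them $\G_F$ acts on the cokernel of $\exp$ through a finite abelian quotient, so they contribute nothing to $\mathscr Q$.

Let $\cH'\subset\cH$ be the space of classes whose restriction to every $U$ lies in $P(U)[1/p]$. It is stable under $G\times\check G$, and it is closed by Lemma~\ref{kum}\,(ii). We claim that $\cH'=\cH$.

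$\bullet$ \emph{$\cH'$ contains the image of $\exp$.} The curve $\bar E$ is supersingular, since it is a quotient of some $J_v$. So, by Cartier duality, an element $\alpha\in T$ is a homomorphism from the formal group of $\E$ to $\widehat{\bf G}_m$ over $\O_C$. The map $\xi\mapsto(\alpha\mapsto d\alpha(\xi))$ identifies $\Lie E$ with $\Hom_{\G_F}(V,C)$ \cite{Ta2}. If $h\in\O(\M_n)\otimes_F\Lie E$ and $s$ is large, then $\exp_E(p^sh)$ is a morphism $U\to E$. The element $\alpha$ carries its Kummer class to that of $\exp(p^sd\alpha(h))$. So the image of $h$ under $\exp$ restricts to an element of $P(U)[1/p]$.

$\bullet$ \emph{$\cH'$ is strictly larger.} It contains the class of a non-zero $f\in\MW_n(E)$. The maps $\exp_E(p^sh)$ have constant reduction, whereas $f|_U$ does not when $U$ is large. By the injectivity in Lemma~\ref{kum}\,(ii), the class of $f$ is not in the image of $\exp$.

The claim now follows from \eqref{cdn}. The right-hand side of Theorem~\ref{C}\,(ii) is $H^1_\et(\M_{n,C},T)^{\G_F}$, and $f\mapsto f^*$ is the Kummer map. By the claim, a class in this group restricts on each $U$ to an element of $P(U)[1/p]$. This element lies in $P(U)$, since the cokernel of the Kummer map is torsion-free. We thus have maps
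$$\MW_n(E)^\wedge_p\to H^1_\et(\M_{n,C},T)^{\G_F}=\big(\varprojlim\nolimits_UP(U)\big)^\Delta\to N^\Delta.$$
The second is injective by Lemma~\ref{kum}\,(i), and the composite is bijective by \eqref{compl}. So the first is bijective.\qed

\subsection{The isogeny theorem}
We prove Theorem~\ref{C}\,(iii), choosing $K$ suitable for both curves. The map is injective because $\MW_n(E)\neq0$. Let $\alpha:\MW_n(E)\to\MW_n(E')$ be non-zero and equivariant. Its transpose gives a non-zero map ${\bf V}(E')\to{\bf V}(E)$. So $\LL(E)\simeq\LL(E')$ and $V_\ell E\simeq V_\ell E'$. By \cite{Ta1}, there is a $\Delta$-equivariant isogeny $\phi:\bar E\to\bar E'$. By Schur's lemma, we may replace $\alpha$ and $\phi$ by non-zero multiples so that $\alpha(f)$ has reduction $\phi\circ\bar f$ for every $f$.

Take $f\neq0$ and a connected component of $\X$ on which it is non-constant. There, up to a translation, the reduction of $(f,\alpha(f))$ takes values in the graph of $\phi$. By Proposition~\ref{alb}, $(f,\alpha(f))$ takes values in a translate of an elliptic curve in $E_C\times E'_C$. This curve defines a quasi-isogeny $\beta:E_C\to E'_C$ with reduction $\phi$. Reduction is injective on homomorphisms and $\phi$ is $\G_F$-invariant, so $\beta$ is defined over $F$. It induces $\alpha$, since the two maps agree on reductions.\qed

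\subsection{The $p$-adic local Langlands correspondence}
Finally, let $F=\Q_p$ and $V=V_pE\otimes L$. The main theorem of \cite[Th.~0.2]{CDN} identifies the multiplicity of $V$ in the $p$-adic \'etale cohomology of the tower with $\JL(E)\otimes\Pi(V)^*$. The group $\varpi^\Z\check G_n$ acts trivially on $\JL(E)$, so it gives an isomorphism of Banach representations
$$\Hom_{\G_{\Q_p}}\big(V,H^1_\et(\M_{n,C},L(1))\big)\simeq\JL(E)\otimes\Pi(V)^*.$$
By Theorem~\ref{C}\,(ii), the unit ball of the left-hand side is the compact module
$$M=\MW_n(E)^\wedge_p\otimes\O_L=\Hom({\bf L}_n(E),\O_L).$$
Let $M'$ be the unit ball of the right-hand side, with its weak topology. After scaling, we have an equivariant injection $M'\to M$ whose cokernel is killed by a power of $p$.

This injection is continuous for the compact topologies. Indeed, let $G_1\subset G$ be an open pro-$p$ subgroup, and let $\mathfrak m$ be the kernel of the augmentation of $\O_L[G_1]$ to the residue field. Each $\mathfrak m^iM'$ is open in $M'$, because $\Pi(V)$ is admissible. Each neighbourhood of $0$ in $M$ contains some $\mathfrak m^iM$, because ${\bf L}_n(E)$ is smooth.

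We now take continuous duals and invert $p$. Since $\JL(E)$ is self-dual, we obtain ${\bf L}_n(E)^\wedge_p\otimes L\simeq\Pi(V)\otimes\JL(E)$, which is Theorem~\ref{C}\,(iv).\qed

\end{document}
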